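\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\bT}{\overline{\mathcal T}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fe}{\mathfrak e}
\newcommand{\kk}{\mathbf k}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\SC}{\mathrm{SC}}
\newcommand{\RG}{\mathrm R\Gamma}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fitt}{Fitt}
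\DeclareMathOperator{\ch}{char}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\loc}{loc}

\begin{document}
\title[Mazur--Tate elements and Selmer groups at every prime]{Mazur--Tate elements and Selmer groups of modular forms at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Mazur--Tate elements of a newform of any weight and level lie in the characteristic ideal of a dual Bloch--Kato Selmer group over any abelian field (real if $p=2$). In particular, they annihilate it. Every prime $p$ is allowed, and there is no hypothesis on the Galois image or on local behaviour. At Eisenstein primes we use a distinguished lattice and an explicit smoothing ideal. For forms with large image and $p\ge5$, we upgrade the inclusion to exact formulas for characteristic and Fitting ideals in terms of equivariant Kurihara numbers. No main conjecture is used.
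\end{abstract}
\maketitle

\section{Introduction}
This article concerns the Galois module structure of Selmer groups of modular forms over finite abelian extensions of $\Q$. We extend Kim's theorem on the Mazur--Tate conjecture \cite{Kim} to all newforms and all primes (Theorems \ref{A} and \ref{B}), and we refine it to an equality (Theorem \ref{C}). We begin with the notation.

Let $p$ be any prime, and fix $\overline\Q_p\simeq\mathbb C$. Let $f=\sum a_\nu e^{2\pi i\nu z}\in S_k(N,\psi)$ be a newform with $k\ge2$, and let $1\le r\le k-1$. Let $K\subseteq\Q(\zeta_m)$ be a subfield, real if $p=2$, and put $G=\Gal(K/\Q)$. The integers $N,m,p$ may have common factors. Let $F/\Q_p$ be a finite extension containing the $a_\nu$ and the character values of $G$, with ring of integers $\cO$ and residue field $\F$. All our statements can be checked on the local factors of $\cO[G]$, so we fix one such factor $R$. The element $\sigma_{-1}$ maps to a sign $\varepsilon\in R$.

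Let $V_f$ be the cohomological representation of $f$, and put
\[V=V_{\overline f}(k-r)\simeq V_f(r)^*(1).\]
Let $V^-$ be the line on which complex conjugation acts by $-\varepsilon$. We let
\[T=\text{the $\cO[G_\Q]$-span of a non-zero vector of }V^-,\qquad W=V/T .\]
This lattice is unique up to homothety. If the residual representation $\overline\rho$ is irreducible, every stable lattice has this form. Put $\cT=T\otimes_\cO R$, where $g$ acts on $R$ by $\sigma_g^{-1}$, and $\bT=\cT\otimes_R\F$. The object of study is the dual Bloch--Kato Selmer group
\[\cX=\bigl(\Sel(K,W)\otimes_{\cO[G]}R\bigr)^\vee .\]
We let $R$ act on Pontryagin duals by $(x\lambda)(s)=\lambda(xs)$. With the contragredient action one applies $\sigma\mapsto\sigma^{-1}$ to the analytic side, as in \cite{BH,EPW}.

For $x\in\Q$, put $\lambda(x)=2\pi i\int_{i\infty}^xf(z)(z-x)^{r-1}dz$. Fix $\Omega\in\mathbb C^\times$ such that
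\[d^{r-1}\bigl(\lambda(a/d)+\varepsilon\lambda(-a/d)\bigr)/\Omega\in\cO\qquad(a\in\Z,\ d\ge1).\]
The optimal period of \cite{Kim} is one such choice. Put $[x]=m^{r-1}(\lambda(x)+\varepsilon\lambda(-x))/2\Omega$. Fix a function $h:\Z/m\to R$ with $h(ua)=\sigma_uh(a)$ for units $u$, and define
\[\theta=\sum_{a\in\Z/m}[a/m]\,h(a).\]
If $h(a)=\sigma_a$ on units and $h=0$ elsewhere, this is the \textbf{Mazur--Tate element}. Other choices of $h$ bring in the elements of lower level.

\subsection{The Mazur--Tate conjecture}
The weak main conjecture of Mazur--Tate \cite[Conj.~3]{MT} asks whether $\theta$ lies in $\Fitt_R(\cX)$. For elliptic curves with large Galois image, see Kim--Kurihara \cite{KK}, Kataoka \cite{Kataoka} and Bullach--Honnor \cite{BH}.

In higher weight, two results concern $K=\Q(\zeta_{p^n})$, and both require large image. Emerton--Pollack--Weston \cite{EPW} prove the inclusion up to an unspecified constant, when $V$ is irreducible at $p$ and the local $L$-factor has no pole. Kim \cite{Kim} removes the constant for $r=k/2$ under the following further conditions: $p\nmid 2N$; $k\le p-1$; the Hecke polynomial at $p$ has distinct roots; $\overline\rho|_{G_{\Q_p}}$ is irreducible; and the dual fine Selmer group over $\Q(\zeta_{p^\infty})$ has no non-zero finite submodule.

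We use Sakamoto's \textbf{characteristic ideal} \cite[App.~C]{Sak}. For $M=R^s/Y$, it is the image $\ch_R(M)$ of $(\bigwedge^sY^*)^*$ in $\bigwedge^sR^s=R$, where $*$ denotes the linear dual. One has $\Fitt_R(M)\subseteq\ch_R(M)\subseteq\mathrm{Ann}_R(M)$. For a prime $q\nmid Nmp$, put
\[P_q(s)=1-a_qq^{-s}\sigma_q^{-1}+\psi(q)q^{k-1-2s}\sigma_q^{-2}.\]
Let $\fe\subseteq R$ be generated by those products $P_q(r-1)P_{q'}(r)$, $q\ne q'$, which are non-zero-divisors. By Chebotarev and Brauer--Nesbitt, $\fe=R$ unless the trivial or the cyclotomic character is a constituent of $\bT$. In particular, $\fe=R$ if $\overline\rho$ is irreducible.

\begin{thm}\label{A}
For all $f,p,r,m,K$ as above,
\[\fe\cdot\theta\subseteq\ch_R(\cX).\]
In particular, $\fe\cdot\theta$ annihilates $\Sel(K,W)\otimes R$.
\end{thm}

\begin{thm}\label{B}
If $\fe=R$, then
\[\theta\cdot\prod_{v\mid mp}\Fitt_R\bigl(H^2(\Q_v,\cT)\bigr)\subseteq\Fitt_R(\cX).\]
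Hence $\theta\in\Fitt_R(\cX)$ if $\bT|_{G_{\Q_v}}$ has no quotient $\F(1)$ for any $v\mid mp$.
\end{thm}

These statements include CM forms, Eisenstein primes and $p=2$. If $K=\Q(\zeta_{p^n})$ and $\overline\rho|_{G_{\Q_p}}$ is irreducible, Theorem \ref{B} gives $\theta\in\Fitt_R(\cX)$ with no other assumption. This contains Kim's theorem: for $p\nmid N$ and $r=k/2$, the functional equation \cite[Ch.~I, \S17]{MTT} passes between his convention and ours.

\subsection{Kurihara numbers and exact formulas}
Suppose $p\ge5$. We say that $f$ has \textbf{large image} if the image of $G_{\Q(\zeta_{p^\infty})}$ on $V_f$ contains a conjugate of $\mathrm{SL}_2(\Z_p)$. Let $\mathcal N_j$ be the set of square-free products of primes $\ell\nmid N$ with $\ell\equiv1\pmod{mp^j}$ and $a_\ell\equiv1+\psi(\ell)\pmod{p^j}$. Fix discrete logarithms $\log_\ell$. For $n\in\mathcal N_j$, the \textbf{equivariant Kurihara number} is
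\[\delta_n=\sum_{a\in\Z/m}\ \sum_{b\in(\Z/n)^\times}\Bigl[\frac am+\frac bn\Bigr]h(a)\prod_{\ell\mid n}\log_\ell(b)\ \in R/p^j .\]
Let $\cI\subseteq R$ be generated by all limits of sequences $\delta_{n_j}$, where $n_j\in\mathcal N_j$ and the number of prime factors of $n_j$ is constant. Thus $\theta=\delta_1\in\cI$. Put $\cI^{-1}=\{x\in R[1/p]:x\cI\subseteq R\}$.

\begin{thm}\label{C}
Suppose that $p\ge5$ and that $f$ has large image.
\begin{enumerate}
\item If $\theta$ is a non-zero-divisor, then $\ch_R(\cX)=\theta\cdot\cI^{-1}$.
\item If $\cI$ has finite index in $R$, then $\Fitt_R(\cX)=\theta\cdot\cI^{-1}$ in each of the following cases:
\begin{enumerate}
\item $\cI$ is principal;
\item $m$ is a power of $p$, $H^2(\Q_p,\cT)=0$, and there is no Tamagawa defect, meaning that $\Fr_v-1$ is bijective on $H^1(I_v,\cT)_{\mathrm{tors}}$ for all $v\ne p$.
\end{enumerate}
\end{enumerate}
\end{thm}

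The ideal $\theta\cI^{-1}$ does not depend on $\Omega$. If $L(f,\chi^{-1},r)\ne0$ for every character $\chi$ of $R$, then $\theta$ is a non-zero-divisor for generic $h$, and $\cI$ then has finite index.

For $K=\Q$, Theorem \ref{C} is the length formula of \cite{KP}. That paper builds on Kurihara's work \cite{Kur}, and the observation that periods cancel in such a quotient comes from it. See \cite{CS,KS} for further results over $\Q$, and \cite{Ang} for elliptic curves over abelian fields of degree prime to $p$. In these formulas the coefficient ring is a discrete valuation ring. Here $p$ may divide $[K:\Q]$, and $\cI$ need not be invertible.

\subsection{The integrality of the Coleman map}
In \cite{Kim,EPW}, an integral Coleman map is constructed locally, and the difficulty is to compare its normalization with $\Omega$. We argue in the opposite direction. We take a Coleman map with uncontrolled denominators and deform it along tamely ramified extensions. Its values on global classes are modular symbols, hence integral. We then show that there are enough global classes to force an integrality statement for the map itself (Theorem \ref{key}). All three theorems follow from that statement.

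\subsection{Further remarks}
\begin{rem}
Patching Euler systems along ultrafilters goes back to Sweeting \cite{Sw}; see also \cite{BB}. Our tame families of modular symbols are close to the horizontal $p$-adic $L$-functions of Kriz--Nordentoft \cite{KN}. Xu \cite{Xu} uses Bockstein maps at tame primes to remove large image hypotheses for odd $p$ and irreducible $\overline\rho$, and attributes the method to Fan--Wan and to a manuscript of OpenAI. Lemma \ref{perturb} and Proposition \ref{regular} are variants of that method. The determinants in \S\ref{det} are modelled on Stark systems, and the choice of $T$ is suggested by Greenberg's conjecture on $\mu$-invariants \cite[Conj.~1.11]{Gr}.
\end{rem}

\begin{rem}
We do not prove the Fitting ideal inclusion without the local factors of Theorem \ref{B}. At Eisenstein primes we treat only the lattice $T$, and we do not know whether $\fe$ is needed when $\Omega$ is optimal.
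\end{rem}

\subsection{Structure of this article}
In \S2 we set up Galois cohomology in tame families. In \S3 we construct Mazur--Tate elements in these families, first from modular symbols and then from Kato's classes. The integrality theorem is proved in \S4. Theorems \ref{A} and \ref{B} are deduced in \S5, and Theorem \ref{C} in \S6.

\section{Galois cohomology in tame families}
Fix distinct primes $q,q'\nmid Nmp$ such that $e=P_q(r-1)P_{q'}(r)$ is a non-zero-divisor. If $\fe=R$, we choose them so that $e$ is a unit. Let $\Sigma$ be a set of primes dividing $Nmp$ and containing all those dividing $mp$. Let $S$ be a finite set of primes containing the divisors of $Nmpqq'$ and the finitely many primes specified in \S\ref{etale}.

\subsection{Auxiliary primes}
Fix a non-principal ultrafilter $\mathfrak U$ on $\{j\ge2\}$. An \textbf{auxiliary prime} is a sequence of primes $\ell=(\ell_j)$ with $\ell_j\equiv1\pmod{p^{j^2}}$, taken modulo $\mathfrak U$. For a finite set $Q$ of auxiliary primes, let $\Q_{Q,j}$ be the compositum of the subfields of degree $p^j$ of the $\Q(\zeta_{\ell_j})$, $\ell\in Q$. This field is real, with Galois group $\Gamma_Q/p^j$, where $\Gamma_Q=\Z_p^Q$. Put
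\[\Lambda_Q=R[[\Gamma_Q]]=R[[X_\ell:\ell\in Q]],\qquad\cT_Q=\cT\otimes_R\Lambda_Q,\qquad\cT_Q^\dagger=\cT_Q^*(1).\]
The group $\mathcal G=\prod_jG_\Q$ acts on $\cT_Q$ through $\mathfrak U$-limits, using the inverse of the tautological character on $\Lambda_Q$. A generator $\gamma_\ell$ of tame inertia at $\ell$ acts by $1+X_\ell$. We choose the Frobenius $\Fr_\ell$ to have trivial $\ell$-component in $\Gamma_Q$. We write $P_\ell=\det(1-\Fr_\ell\mid\cT_Q)$, which is the limit of the $P_{\ell_j}(r)$. The symbol $\doteq$ denotes equality up to a unit of $\Lambda_Q$, and $Q\ell$ means $Q\cup\{\ell\}$.

For a subquotient $M$ of $\cT_Q$ or $\cT_Q^\dagger$, put
\[H^1(Q,M)=\varprojlim_a\prod\nolimits_{\mathfrak U}H^1(G_{\Q,S\cup Q_j},M/\fm^aM),\]
where $\fm$ is the maximal ideal of $\Lambda_Q$. Taking limits of cocycles embeds this group in $H^1(\mathcal G,M)$.

We use Chebotarev's theorem one index $j$ at a time. Given $\tau=(\tau_j)$ with each $\tau_j$ fixing $\mu_{p^\infty}$, and given finite Galois extensions $L_j/\Q$, there is an auxiliary prime $\ell\notin Q$ with $\Fr_{\ell_j}=\tau_j$ on $L_j$. In particular, we can make $\Fr_\ell$ agree with $\tau$ on $\cT_Q$, on finitely many given cocycles, and on the $p^j$-th roots of the primes in $S\cup Q_j$. We then say that \emph{$\ell$ has Frobenius $\tau$}.

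\subsection{Selmer complexes}
The perfect complexes below are first defined over $R[\Gamma_Q/p^j]$. Their minimal free models have ranks bounded in $j$. We obtain complexes over $\Lambda_Q$, and maps between them, by taking $\mathfrak U$-limits of matrices. With finite coefficients, the cohomology of the limit is the ultraproduct of the cohomology groups. Thus exact triangles, base change and duality pass to the limit. Tensor products of complexes are derived.

Put $A_v=\RG(\Q_v,\cT_Q)$ and $\cT_Q^-=(T\cap V^-)\otimes\Lambda_Q$. For $v\in S\setminus\Sigma$, let $H_v$ be the torsion-free quotient of $H^1(I_v,T)$. There are natural maps $A_v\to J_v$, where
\[J_v=\bigl[H_v\otimes\Lambda_Q\xrightarrow{\Fr_v-1}H_v\otimes\Lambda_Q\bigr],\qquad
J_\infty=\bigl[\cT_Q/\cT_Q^-\xrightarrow{\iota+1}\cT_Q\xrightarrow{\iota-1}\cT_Q\to\cdots\bigr].\]
Both complexes start in degree $1$, and $\iota$ is complex conjugation. Let $C_Q$ be the fibre of
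\[\RG(G_{\Q,S\cup Q},\cT_Q)\longrightarrow J_\infty\oplus\bigoplus_{v\in S\setminus\Sigma}J_v .\]
Define $C_Q^\flat$ in the same way, but with $J_q=A_q$ and $J_{q'}=0$.

By Poitou--Tate, global $H^2$ surjects onto the sum of the local $H^2$ once one finite place is omitted, and global cohomology agrees with that of $\mathbb R$ in degrees $\ge3$. Hence $C_Q$ and $C_Q^\flat$ are perfect, also for $p=2$, of amplitudes $[0,2]$ and $[1,2]$ respectively. Both have Euler characteristic $-1$, and $H^2(C_Q^\flat)$ surjects onto $\bigoplus_{v\in\Sigma\cup Q}H^2(A_v)$.

Let $B_Q$ be the fibre of $\RG(G_{\Q,S\cup Q},\cT_Q)\to\bigoplus_{v\in S\cup Q\cup\{\infty\}}A_v$. For a quotient ring $D$ of $\Lambda_Q$, Poitou--Tate duality gives
\begin{equation}\label{PT}
\Hom(B_Q\otimes D,D[-2])\simeq H^1(Q,\cT_Q^\dagger\otimes D).
\end{equation}
Under this isomorphism, the boundary maps from local $H^1$ become the local Tate pairings.

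\subsection{Determinants}\label{det}
Fix minimal free models of the $A_v$ for $v\in\Sigma$, and let $A=[A^0\to A^1\xrightarrow{d}A^2]$ be their sum. Put $t=1+\operatorname{rank}A^2$, and write $d=(d_1,\dots,d_{t-1})$ in a basis of $A^2$.

For $\ell\in Q$, we have $\ell_j\to1$ in $\Z_p$. So $A_\ell$ is the Koszul complex of $X_\ell$ and $\Fr_\ell-1$ on $\cT_Q$. The two components $s_\ell,u_\ell$ of a $1$-cochain are its values at $\gamma_\ell$ and $\Fr_\ell$. By the surjectivity above, $C_Q^\flat$ is represented by a map of free modules
\begin{equation}\label{model}
M\longrightarrow M'\oplus A^2\oplus\bigoplus_{\ell\in Q}\cT_Q,\qquad
\bigl(d',\ d\circ\loc,\ ((\Fr_\ell-1)s_\ell-X_\ell u_\ell)_\ell\bigr),
\end{equation}
where $\loc:M\to A^1$ is localization. Setting $X_\ell=0$ and replacing the $\ell$-component by $s_\ell$ imposes the unramified condition at $\ell$. This gives a model of $C^\flat_{Q\setminus\ell}$.

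For $\varphi_1,\dots,\varphi_t\in(A^1)^*$, replace $d$ in \eqref{model} by $(\varphi_1,\dots,\varphi_t)$. The matrix becomes square, and its determinant defines a linear map
\[\Delta_Q:\textstyle\bigwedge^t(A^1)^*\longrightarrow\Lambda_Q .\]
For these compatible models we have
\begin{equation}\label{normD}
\Delta_Q\equiv P_\ell\,\Delta_{Q\setminus\ell}\pmod{X_\ell}.
\end{equation}

Suppose that $H^2(C_Q)$ is torsion. Then a generator of $\det^{-1}C_Q$ gives a basis $\epsilon_Q$ of $H^1(C_Q)$ over the total ring of fractions. Wherever $C_Q$ is represented by an $s\times(s+1)$ matrix, $\epsilon_Q$ is a unit times the vector of signed maximal minors. Passing to $C_Q^\flat$ multiplies this basis by $e_Q=P_q(r-1)P_{q'}(r)\in\Lambda_Q$. Hence, for a linear form $\phi$ on $A^1$ that kills coboundaries,
\begin{equation}\label{Deps}
\Delta_Q(\phi\wedge d_1\wedge\dots\wedge d_{t-1})\doteq e_Q\,\phi(\epsilon_Q).
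\end{equation}
Here and below we omit $\loc$ when evaluating $\phi$ on global classes.

\subsection{Bases and extensions}
A \textbf{base} is a finite set $Q_0$ of at least two auxiliary primes, with a member $\ell_0$ such that:
\begin{itemize}
\item the image of $P_{\ell_0}$ in $R$ is a non-zero-divisor;
\item every member of $S\cup(Q_0\setminus\ell_0)$ has non-trivial Frobenius in $\Gamma_{\ell_0}$.
\end{itemize}

Every non-empty $Q$ lies in a base $Q\ell_0$. Indeed, $V$ is absolutely irreducible, so $\det(1-\tau\mid V)\ne0$ on a non-empty open subset of $G_{\Q^{\mathrm{ab}}}$. For $v\in S$, the subgroup fixing all $p$-power roots of $v$ has infinite index, so it is nowhere dense. Choose $\tau$ in the open set and outside these subgroups. Multiply it by inertia elements at the $\ell_j$, $\ell\in Q$, so that it moves each $\ell_j^{1/p}$. Let $\ell_0$ have this Frobenius.

An \textbf{extension} of a base is obtained by finitely many steps $Q\subset Q\ell$ of the following kind: every $v\in S$ splits completely in $\Q_{\ell,j}$, and $\Fr_\ell$ acts on $\cT_Q$ as a non-trivial element of $\Gamma_Q$.

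From now on we fix a base $Q_0$. We write $\Lambda_0=\Lambda_{Q_0}$ and let $\cK$ be its total ring of fractions. For subsets and extensions of $Q_0$, the complex $A$ is obtained from the one over $\Lambda_0$ by base change. No $v\in S$ splits in $\Gamma_{\ell_0}$. Therefore, over $\cK$ and over $\mathrm{Frac}\,\F[[\Gamma_{Q_0}]]$, the complexes $A_v$ and $J_v$ for $v\in S\setminus p$ are acyclic, and $A_p$ has only an $H^1$, of rank two.

\section{Mazur--Tate elements in tame families}
\subsection{Betti construction}
For $n=\prod_{\ell\in Q}\ell_j$, put
\[\theta_n=\sum_{a\in\Z/m}\ \sum_{b\in(\Z/n)^\times}\Bigl[\frac am+\frac bn\Bigr]h(a)\,\sigma_b\ \in\ \tfrac12R[\Gamma_Q/p^j],\]
and let $\theta_Q$ be the limit. Thus $\theta_\emptyset=\theta$. For $Q\ne\emptyset$, the involution $(a,b)\mapsto(-a,-b)$ has no fixed point and preserves the summands. So $\theta_Q\in\Lambda_Q$, also for $p=2$.

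The Hecke relation at a prime $\ell\nmid N$ gives
\[\sum_{b\bmod\ell}\lambda(x+b/\ell)=a_\ell\ell^{1-r}\lambda(\ell x)-\psi(\ell)\ell^{k-2r}\lambda(\ell^2x).\]
It follows that $\theta_{n\ell}$ projects to $-\langle\ell\rangle(\ell P_\ell(r)-\ell+1)\theta_n$, where $\langle\ell\rangle$ is the class of $\ell$ in $\Gamma_Q/p^j$. In the limit,
\begin{equation}\label{normT}
\theta_Q\bmod X_\ell\ \doteq\ P_\ell\,\theta_{Q\setminus\ell}.
\end{equation}

\subsection{\'Etale construction}\label{etale}
Let $\chi:R\to\cO$ be a character. Let $g$ be the newform attached to $f\otimes\chi^{-1}$, and put $V_\chi=V\otimes\chi^{-1}=V_{\overline g}(k-r)$. We use the following results of Kato \cite[Prop.~8.12, Thms.~6.6 and 9.7]{Kato}. There are a finite set of primes $S_g$, two further primes $c_1,c_2$, and classes $z_n\in H^1(\Q(\zeta_n),V_\chi)$ for square-free $n$ prime to these and to $Nm$, with three properties.
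\begin{itemize}
\item They come from one fixed lattice and are unramified outside $Nmp$.
\item The corestriction of $z_{n\ell}$ is $\chi(P_\ell(r))z_n$, with $\sigma_\ell$ acting also on $\Q(\zeta_n)$.
\item For even characters $\eta$ modulo $n$, in a fixed basis of $\mathbf D^0_{\mathrm{dR}}(V_\chi)$,
\[\sum_b\eta(b)\sigma_b\exp^*(z_n)=\mu(\eta)\,L^{(S_gn)}(g,\eta,r).\]
Here the Euler factors at $S_g$ and $n$ are omitted, and $\mu(\eta)=C\prod_{i=1}^2(c_i^2-c_i^{w_i}\eta(c_i)^{-1})$ for fixed integers $w_i$ and a constant $C\ne0$.
\end{itemize}
These are Kato's elements with $r'=k-1$ and $\xi=a(A)$, taking $c_i\equiv1$ modulo $6pA$ and modulo the level of $g$. A symbol $a(A)$ with $C\ne0$ exists by \cite[Thm.~13.5, Lem.~13.11]{Kato}. We require $S$ to contain $S_g\cup\{c_1,c_2\}$ for every $\chi$.

\begin{lem}\label{bounded}
Let $V'$ be a de Rham representation of $G_{\Q_p}$ and $x\in\mathbf D_{\mathrm{dR}}(V')$. The classes $\exp(b\otimes x)\in H^1(L,V')$ have bounded denominators as $L$ runs over the finite unramified extensions of $\Q_p$ and $b$ over $\cO_L$.
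\end{lem}
\begin{proof}
For $i$ large, they are computed from the exact sequence of Banach representations
\[0\to V'\to V'\otimes(\mathbf B_{\mathrm{cris}}^{\varphi=1}\cap\mathrm{Fil}^{-i})\to V'\otimes\mathrm{Fil}^{-i}\mathbf B_{\mathrm{dR}}/\mathbf B_{\mathrm{dR}}^+\to0\]
(see \cite{BK,Col}). The set $W(\overline\F_p)x$ is bounded. By the open mapping theorem it has a bounded set of lifts, and the resulting cocycles are uniformly bounded.
\end{proof}

Let $Z\subseteq A^1\otimes R$ be the module of cocycles whose classes lie in $\bigoplus_{v\in\Sigma}H^1_f(\Q_v,\cT[1/p])$. It is $\cO$-saturated. The local Euler characteristic formula and the dimension formula for $H^1_f$ show that it has corank $t$ at every character of $R$.

\begin{prop}\label{coleman}
There are a linear form $\phi:A^1\to\Lambda_0[1/p]$ killing coboundaries and, for each extension $Q$, a class $z_Q\in H^1(C_Q\otimes_{\Lambda_0}\cK)$, such that:
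\begin{enumerate}
\item $\theta_Q=\phi(z_Q)$, and $z_{Q\ell}\bmod X_\ell\doteq P_\ell z_Q$ at each extension step;
\item if $\cA_\chi$ is the local ring of $\Lambda_0$ at the kernel of $\Lambda_0\to R\xrightarrow{\chi}\cO$, then every element of $Z\otimes_\chi F$ lifts to a cocycle in $A^1\otimes\cA_\chi$ killed by $\phi$.
\end{enumerate}
\end{prop}
\begin{proof}
Since $p$ is inverted, we may treat each $\chi$ separately. Let $x\in\mathbf D_{\mathrm{dR}}(V_\chi^\dagger)$ be dual to the basis used above. Put
\[y_n=\exp(\mathrm{Tr}(\zeta_n)\otimes x),\qquad\phi_n(z)=\sum_{\sigma\in\Gamma_Q/p^j}\langle z,\sigma y_n\rangle\sigma,\]
where the trace is taken to $\Q_{Q,j}$. This is the pairing of Kurihara used in \cite{Kim}. By Lemma \ref{bounded}, a fixed multiple of $y_n$ lifts to an integral class. The limit for $Q_0$ defines $\phi$, which we extend by zero on $A_v$ for $v\ne p$.

In an extension step, $p$ splits in $\Q_{\ell,j}$, and the trace of $\zeta_{\ell_j}$ generates a normal integral basis. So for an extension $Q$, the limit of the $\phi_n$ is $\phi$ times a unit of $\Z_p[[\Gamma_Q]]$. This unit does not depend on $\chi$.

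Let $\eta$ have conductor $n$ and Gauss sum $\tau(\eta)$. Kato's formula gives
\[\eta(\phi_n(z_n))=\tau(\eta)\,\mu(\eta^{-1})\,L^{(S_g)}(g,\eta^{-1},r).\]
On the other hand, $\chi\eta(\theta_n)$ is a constant times the value at $s=r$ of
\[\tau(\eta)\sum_\nu a_\nu\widehat h(\nu)\eta^{-1}(\nu)\nu^{-s},\qquad\widehat h(\nu)=\sum_a\chi(h(a))e^{2\pi i\nu a/m}.\]
The function $\widehat h$ is periodic, and $\widehat h(u\nu)=\chi^{-1}(u)\widehat h(\nu)$ for units $u$. So the Dirichlet series is $L^{(S)}(g,\eta^{-1},s)$ times a rational function of the $\eta(v)^{-1}v^{-s}$, $v\in S$. Its denominator is a product of one-variable polynomials with constant term $1$.

Consequently there are Laurent polynomials $b_1,b_2$ in the $\langle v\rangle$, $v\in S$, independent of $n$, such that
\begin{equation}\label{diff}
b_1\chi(\theta_n)-b_2\phi_n(z_n)
\end{equation}
vanishes at all characters of conductor $n$. Moreover $b_1$ is a product of non-zero one-variable polynomials over $F$. After applying an $F$-linear projection, we may also take $b_2$ over $F$.

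Now $\phi_{n\ell}(z_{n\ell})$ projects to $-\langle\ell\rangle\chi(P_\ell(r))\phi_n(z_n)$. Modulo $\ell-1$, this is the relation satisfied by $\theta_n$. Hence every character value of \eqref{diff} is divisible by $p^{j^2-O(1)}$, and its coefficients are divisible by $p^{j^2-|Q|j-O(1)}$. So its limit is zero. The limits of $b_1$ and $b_2$ come from $\Lambda_0[1/p]$, and that of $b_1$ is non-zero. We obtain (1) by taking for $z_Q$ the limit of the $z_n$, multiplied by $b_2/b_1$ and by the unit above.

For (2), coboundaries lift, and so do unramified classes at $v\ne p$. It remains to treat $H^1_f(\Q_p,V_\chi)$. The Frobenius eigenvalues on $\mathbf D_{\mathrm{cris}}(V_g)$ have complex absolute value at most $p^{(k-1)/2}$. We apply \cite[\S3]{BK} in two cases.

If $r\ge k/2$, then $\mathbf D_{\mathrm{cris}}(V_\chi^\dagger)^{\varphi=1}=0$. So $H^2(\Q_p,V_\chi)=0$, and $\phi$ specializes to a non-zero form with kernel $H^1_f$. Thus $(d,\phi)$ is surjective on $A^1_p\otimes\cA_\chi$, and its kernel commutes with specialization.

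If $r<k/2$, then $\mathbf D_{\mathrm{cris}}(V_\chi)^{\varphi=1}=0$, so $H^1_f$ is spanned by a class $\exp(x')$. Up to sign, this class lifts to the limit of $\exp(\mathrm{Tr}(\zeta_n)\otimes x')$. That limit is killed by $\phi$, because the images of the two exponential maps are orthogonal.
\end{proof}

\section{The integrality theorem}
Let $Z^\perp\subseteq(A^1\otimes R)^*$ be the annihilator of $Z$. It has rank $t$.

\begin{thm}\label{key}
For every base $Q_0$ there is $\Phi\in\bigwedge^t_{\Lambda_0}(A^1)^*$ such that:
\begin{enumerate}
\item $e_Q\theta_Q\doteq\Delta_Q(\Phi)$ for every $Q\subseteq Q_0$;
\item the specialization $\Phi_R$ of $\Phi$ to $R$ lies in $\bigwedge^tZ^\perp[1/p]$.
\end{enumerate}
\end{thm}

\subsection{The choice of auxiliary primes}
Let $Q$ be an extension and $\fP\subset\Lambda_Q$ a prime of height at most one. Put $D=\Lambda_Q/\fP$ and $\kk=\mathrm{Frac}(D)$, and denote base change by a subscript.

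Each $P_\ell$, $\ell\in Q$, is a non-zero-divisor modulo $X_\ell$. So $\fP$ does not contain both, and $A_{\ell,\kk}$ is acyclic. Since $\dim D\ge2$, some $\gamma=\gamma_\ell$ acts on $\cT_\kk$ by a scalar $u$ of infinite order. In particular, $\cT_\kk$ and $\cT_\kk^\dagger$ have no invariants.

Let $\cH\subseteq\mathcal G$ consist of the elements that act trivially on $\cT_Q$ and whose components all fix $\Q(T,\mu_{mp^\infty},S^{1/p^\infty})$. The element $\gamma$ is central in $\mathcal G/\cH$. By Sah's lemma, restriction to $\cH$ is therefore injective on $H^1$ of any subquotient of $\cT_\kk$ or $\cT_\kk^\dagger$. For a class $c$, the $\kk$-span of $c(\cH)$ is Galois stable. We call $c$ \textbf{full} if this span is the whole representation. If $\kk$ has characteristic zero, every non-zero class is full.

\begin{lem}\label{tau}
If $c$ is full for $\cT_\kk$ and $c^\dagger$ is a non-zero class for $\cT_\kk^\dagger$, then $\langle c(\tau),c^\dagger(\tau)\rangle\ne0$ for some $\tau\in\cH$.
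\end{lem}
\begin{proof}
Otherwise, polarization gives $\langle c(\tau),c^\dagger(\tau')\rangle+\langle c(\tau'),c^\dagger(\tau)\rangle=0$ on $\cH\times\cH$. Conjugating $\tau$ by $\gamma$ multiplies the two terms by $u$ and $u^{-1}$. So both terms vanish, and $c^\dagger(\cH)=0$.
\end{proof}

Let $U\to A_D$ be a map of perfect complexes with cone $J$. Assume that $H^2(U_\kk)=0$ and $H^0(J_\kk)=0$. Let $\SC_Q$ be the fibre of $C_Q\otimes D\to J$. For an extension step, define $\SC_{Q\ell}$ over $D[[X_\ell]]$ in the same way. Then $H^1(\SC_{Q,\kk})$ injects into global cohomology. Also $H^2(B_{Q,\kk})\to H^2(\SC_{Q,\kk})$ is onto, because no local condition has an $H^2$ over $\kk$.

\begin{lem}\label{perturb}
Suppose that $c\in H^1(\SC_{Q,\kk})$ is full and $H^2(\SC_{Q,\kk})\ne0$. There is an extension $Q\ell$ with $P_\ell\notin\fP$ such that $c$ does not lift to $H^1(\SC_{Q\ell}\otimes\kk[X_\ell]/X_\ell^2)$. In particular, $\dim H^2$ drops on passing from $(Q,\fP)$ to $(Q\ell,\fP\Lambda_{Q\ell})$.
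\end{lem}
\begin{proof}
Scale $c$ so that it is defined over $D$. Choose $\xi:\SC_Q\to D[-2]$ that is non-zero over $\kk$. By \eqref{PT}, it gives a class $c^\dagger$ that is non-zero over $\kk$. Take $\tau$ as in Lemma \ref{tau}, and put $\tau_i=\tau\gamma^{p^i}$.

This element acts on $\cT_D$ by $1+y$, where $y=u^{p^i}-1\ne0$. As $i\to\infty$, we have $y\to0$, $c(\tau_i)\to c(\tau)$ and $c^\dagger(\tau_i)\to c^\dagger(\tau)$. So we can fix $i$ with
\begin{equation}\label{noty}
\langle c(\tau_i),c^\dagger(\tau_i)\rangle\notin yD .
\end{equation}
Let $\ell$ have Frobenius $\tau_i$, so that $P_\ell=y^2$ in $D$. Represent the triangle
\[\SC_Q\longrightarrow\SC_{Q\ell}/X_\ell\longrightarrow[\cT_D\xrightarrow{\,y\,}\cT_D]\]
by a termwise split exact sequence. The last complex is in degrees $1$ and $2$.

Let $\beta$ be a $2$-cocycle of the middle complex that represents the obstruction to lifting $c$. By the description of $A_\ell$, its image $w\in\cT_D$ is congruent to $-c(\tau_i)$ modulo $y$. Regard $w$ as an element of degree $1$ and lift it to a cochain $\widetilde w$. Then $y\beta-d\widetilde w$ is a cocycle of $\SC_Q$. Modulo $y$, it represents up to sign the boundary of the singular class $w$ at $\ell$.

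By duality, the value of $\xi$ on this cocycle is congruent modulo $y$ to a unit times $\langle c(\tau_i),c^\dagger(\tau_i)\rangle$. It is non-zero by \eqref{noty}. The first arrow of the triangle is a quasi-isomorphism over $\kk$, so $\beta$ is non-zero over $\kk$. Finally, a non-zero obstruction means that the minimal model over $\kk[[X_\ell]]$ has a non-zero differential into degree $2$.
\end{proof}

By semicontinuity, an extension step with $P_\ell\notin\fP$ never increases these dimensions.

\subsection{Kato's classes and determinants}
Apply Lemma \ref{perturb} repeatedly at the minimal primes, with $U=A$. There is always a non-zero class $c$, since the Euler characteristic is $-1$. We obtain an extension $Q_1$ such that $H^2(C_Q)$ is torsion for $Q_1$ and all its further extensions $Q$. For these $Q$, write $z_Q=\alpha_Q\epsilon_Q$.

At the generic points of $X_\ell=0$, the module $H^2(C_{Q\ell})$ vanishes, so $\epsilon_{Q\ell}$ is a basis of $H^1$. It reduces to a unit times $P_\ell\epsilon_Q$. Hence $\alpha_{Q\ell}$ is regular there, and
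\begin{equation}\label{compat}
\alpha_{Q\ell}\bmod X_\ell\doteq\alpha_Q .
\end{equation}

\begin{prop}\label{regular}
We have $\alpha_Q\in\Lambda_Q\otimes_{\Lambda_0}\cK$.
\end{prop}
\begin{proof}
This ring is regular. If the claim fails, choose $Q$ and a height one pole $\fP$ of $\alpha_Q$ in this ring with $s=\dim H^2(C_{Q,\kk})$ minimal. Then $s\ge1$, since otherwise $\epsilon_Q$ is a basis at $\fP$. Let $c$ generate $H^1(C_Q)_\fP$. Its reduction is non-zero, so Lemma \ref{perturb} applies to it with $U=A$. Let $\ell$ be the resulting prime, and put $X=X_\ell$.

The local ring $\cA$ of $\Lambda_{Q\ell}$ at $(\fP,X)$ is regular of dimension two. By \eqref{compat}, $\alpha_{Q\ell}\notin\cA$. So $\alpha_{Q\ell}$ has a pole along a prime element $\varpi\in\cA$ that is coprime to $X$. Over $\cA$, the complex $C_{Q\ell}$ is given by an $s\times(s+1)$ matrix $E$. The minimality of $s$ forces $E=\varpi E'$.

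Lift $c$ to $\widetilde c\in\cA^{s+1}$. Then $X$ divides $E\widetilde c=\varpi E'\widetilde c$, so $\varpi X$ divides $E\widetilde c$. Thus $E\widetilde c\equiv0$ modulo $(\fP,X^2)$. This contradicts the choice of $\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{key}}
Put $\Phi_Q=\alpha_Q\,\phi\wedge d_1\wedge\dots\wedge d_{t-1}$. Let $\Phi\in\bigwedge^t(A^1)^*\otimes\cK$ be obtained from $\Phi_{Q_1}$ by setting $X_\ell=0$ for $\ell\notin Q_0$. This makes sense by Proposition \ref{regular}. By \eqref{compat}, any further extension $Q$ gives the same $\Phi$ up to a unit.

\subsubsection{Step 1: reduction to height one primes}
By Proposition \ref{coleman}(1) and \eqref{Deps}, we have $e_Q\theta_Q\doteq\Delta_Q(\Phi_Q)$. Using \eqref{normD} and \eqref{normT}, we remove primes one at a time and cancel their Euler factors. We first remove those outside $Q_0$, in reverse order, then those in $Q_0\setminus\ell_0$, and last $\ell_0$. Each cancelled factor is a non-zero-divisor. So (1) follows once $\Phi$ is integral.

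The same holds for (2). The lifts in Proposition \ref{coleman}(2) contract $\Phi$ to zero, so every element of $Z$ contracts $\Phi_R$ to zero.

Since $\Lambda_0$ is Cohen--Macaulay, integrality can be checked at each height one prime $\fp$. It suffices to find an extension $Q$ of $Q_1$ for which $\Phi_Q$ is integral at $\fP=\fp\Lambda_Q$. Indeed, the denominators of $\Phi_Q$ lie in $\Lambda_0$, and a $\fp$-primary ideal generates a $\fP$-primary ideal. So all coefficients of the power series $\Phi_Q$ are then integral at $\fp$.

\subsubsection{Step 2: characteristic zero}
Suppose $p\notin\fp$, so that $\Lambda_{0,\fp}$ is a discrete valuation ring. We may assume that $\phi\wedge d_1\wedge\dots\wedge d_{t-1}$ is non-zero there. Let $Z'\subseteq A^1_\fp$ be the common kernel of $\phi$ and $d$. Then $A^1_\fp/Z'$ is free of rank $t$, and $\Phi_Q$ is a scalar $b_Q$ times a basis of $\bigwedge^t(A^1_\fp/Z')^*$.

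The Selmer complex over $\Lambda_{Q,\fP}$ with local condition $U=[A^0\to Z']$ is represented by a square matrix. Up to a unit, $\theta_Q$ is $b_Q$ times its determinant. Choose a model over $D$ of $U_\kk$. By Lemma \ref{perturb}, we can enlarge $Q$ until this complex is acyclic over $\kk$. The determinant is then a unit. Since $\theta_Q$ is integral, so is $b_Q$.

\subsubsection{Step 3: generic vanishing in characteristic $p$}
Suppose $p\in\fp$, so that $\kk=\mathrm{Frac}\,\F[[\Gamma_Q]]$. By the choice of $T$, the line $\bT^-$ is not Galois stable. Hence $\bT$ has at most two stable lines $L$. Each satisfies $L\cap\bT^-=0$, so $\iota$ acts trivially on it. Since $\F$ is algebraically closed in $\kk$, the $L_\kk$ are the only stable lines of $\cT_\kk$.

Form the complex $C_Q(L)$ for $L\otimes\F[[\Gamma_Q]]$, with no condition at the finite places of $S$ and with $L^-=0$ in the definition of $J_\infty$. It has Euler characteristic $0$. Lemma \ref{perturb} and its proof apply to $L$, for which every non-zero class is full. So after enlarging $Q$, each $C_Q(L)_\kk$ is acyclic, and it remains so in further extensions.

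Now every non-zero $c\in H^1(C_{Q,\kk})$ is full. Otherwise $c(\cH)\subseteq L_\kk$ for some $L$. By the injectivity of restriction, $c$ is then represented by a cocycle with values in $L_\kk$. The condition at infinity gives $c(\iota)\in L_\kk\cap\cT_\kk^-=0$. So $c$ comes from $H^1(C_Q(L)_\kk)=0$.

Applying Lemma \ref{perturb} with $U=A$, we may therefore assume that $H^2(C_{Q,\kk})=0$. Then $\epsilon_Q$ is a basis of $H^1(C_Q)_\fP$, and its reduction $c$ is full.

\subsubsection{Step 4: a Kolyvagin derivative}
At $\fP$, the complex $A$ is quasi-isomorphic to the free module $H=H^1(A_p)_\fP$, placed in degree $1$. We must show that $\alpha_Q\phi$ is integral on $H$. It is integral on $\epsilon_Q$, where its value is $\theta_Q$.

Let $\xi$ be a non-zero linear form on $H_\kk$ that kills $c$. By Nakayama's lemma, it suffices to find, for each such $\xi$, an element $\kappa\in H$ with $\xi(\kappa)\ne0$ on which $\alpha_Q\phi$ is integral.

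By \eqref{PT}, $\xi$ is the Tate pairing at $p$ with a non-zero global class $c^\dagger$ that is orthogonal to our condition at infinity. Choose $\tau$ as in Lemma \ref{tau}. Make any extension step $Q\ell'$, and put $Y=X_{\ell'}$. Multiply $\tau$ by an inertia element at $\ell'$ so that it acts on $\cT_{Q\ell'}$ as $1+Y$. This does not change $c(\tau)$ or $c^\dagger(\tau)$. Let $\ell$ have this Frobenius, and put $X=X_\ell$.

Over $\cA=\Lambda_{Q,\fP}[[X,Y]]$, a minimal model of $C_{Q\ell'\ell}$ is
\[Ys_\ell-Xu_\ell:\cA^3\longrightarrow\cT_\cA .\]
Here $s_\ell$ is onto, since $H^2(C_{Q,\kk})=0$. Write $\cA^3=\cA x\oplus\cT_\cA$, where $s_\ell$ is the second projection and $x$ lifts $\epsilon_Q$. Let $w$ be the restriction of $u_\ell$ to $\cT_\cA$. Up to a unit,
\[\epsilon_{Q\ell'\ell}=\det(Y-Xw)\,x+X\operatorname{adj}(Y-Xw)\,u_\ell(x).\]
This vector vanishes to order two at $X=Y=0$. Its coefficient $\kappa$ of $XY$ is a global class over $\Lambda_{Q,\fP}$, and $s_\ell(\kappa)=\epsilon_Q(\Fr_\ell)$.

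Compare the coefficients of $XY$ in $\theta_{Q\ell'\ell}=\alpha_{Q\ell'\ell}\,\phi(\epsilon_{Q\ell'\ell})$. By Proposition \ref{regular} and \eqref{compat}, the right side contributes a unit times $\alpha_Q\phi(\kappa)$. The left side is integral, so $\alpha_Q\phi(\kappa)$ is integral.

Finally, over $\kk$, only $p$ and $\ell$ contribute to the sum of the local invariants of $\kappa\cup c^\dagger$. Hence $\xi(\kappa)$ is a unit times $\langle c(\tau),c^\dagger(\tau)\rangle$, which is non-zero. This proves Theorem \ref{key}.\qed

\section{Towards the weak main conjecture of Mazur--Tate}
\subsection{Characteristic ideals}
The ring $R$ is Gorenstein. So $R^\vee\simeq R[1/p]/R$ is injective, and $\Hom_R(-,R)$ is exact and reflexive on $\cO$-torsion-free modules of finite type. Unwinding the definition gives
\begin{equation}\label{chdef}
\ch_R(R^s/Y)=\{x\in R:\ x\det\beta\in R\ \text{ for all }\beta\in M_s(R[1/p])\text{ with }\beta Y\subseteq R^s\}.
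\end{equation}

\begin{lem}\label{subq}
If $M_1$ is a subquotient of a finitely generated module $M_2$, then $\ch_R(M_2)\subseteq\ch_R(M_1)$.
\end{lem}
\begin{proof}
Write $M_2=R^s/Y$. Consider all square matrices over $R[1/p]$ that lift a matrix $(\lambda_i(m_j))$, with $m_j\in M_2$ and $\lambda_i\in\Hom_R(M_2,R^\vee)$. They include the matrices $\beta$ of \eqref{chdef}. Conversely, each has the form $\beta'E+E'$, where $E,E'$ are integral and the rows of $\beta'$ are integral on $Y$. Its determinant is an $R$-linear combination of minors of $\beta'$, and hence of determinants $\det\beta$.

So $\ch_R(M_2)$ consists of the elements of $R$ that clear the denominators of all these determinants. Since $R^\vee$ is injective, every such matrix for $M_1$ is also one for $M_2$.
\end{proof}

\subsection{A presentation of the Selmer group}\label{pres}
Take $Q=\emptyset$ in \eqref{model}. Let $\mathcal S\subseteq H^1(C^\flat_\emptyset\otimes R^\vee)$ consist of the classes satisfying the Bloch--Kato condition at $\Sigma$. The cocycles of $A\otimes R^\vee$ satisfying this condition form $Z\otimes\Q_p/\Z_p$. Thus $\mathcal S$ is the kernel of $M\to M'\oplus A^1/Z$ after tensoring with $\Q_p/\Z_p$. Dually,
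\begin{equation}\label{coker}
\mathcal S^\vee=\operatorname{coker}\bigl(M'^*\oplus Z^\perp\longrightarrow M^*\bigr).
\end{equation}
The source and target have the same rank $s$. Therefore
\begin{equation}\label{fitt}
\Fitt_R(\mathcal S^\vee)=\Delta_\emptyset\bigl(\textstyle\bigwedge^tZ^\perp\bigr).
\end{equation}

The image of $\mathcal S$ in $H^1(K,W)\otimes R$ consists of the classes that are Bloch--Kato at $\Sigma$, trivial at $q$ and $\infty$, unrestricted at $q'$, and unramified elsewhere. The Bloch--Kato condition at $q$ is trivial, because $P_q(r-1)=\det(1-\Fr_q\mid\cT)$ is a non-zero-divisor. So this image contains the Selmer group, and $\cX$ is a subquotient of $\mathcal S^\vee$.

If $e$ is a unit, then $C^\flat_\emptyset\simeq C_\emptyset$. In that case $\mathcal S$ injects into $H^1(K,W)$, and $\cX$ is a quotient of $\mathcal S^\vee$. If in addition there is no Tamagawa defect outside $\Sigma$, then the unramified and Bloch--Kato conditions agree there, and $\cX=\mathcal S^\vee$.

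\subsection{Proof of Theorems \ref{A} and \ref{B}}
Let $\Sigma$ be the set of primes dividing $mp$. Apply Theorem \ref{key} to any base, and let $\omega$ be a basis of $\det M'^*$.

Let $\beta:M^*\to R[1/p]^s$ be integral on the image of $M'^*\oplus Z^\perp$. Then $e\theta\det\beta$ is a unit times the image of $\omega\wedge\Phi_R$ under the map $M'^*\oplus Z^\perp\to R^s$ induced by $\beta$. Since $Z^\perp$ is saturated, this map extends to $M'^*\oplus(A^1)^*$. Since $\Phi_R\in\bigwedge^t(A^1)^*$, we get $e\theta\det\beta\in R$. So $e\theta\in\ch_R(\mathcal S^\vee)$ by \eqref{chdef}. Lemma \ref{subq} now gives Theorem \ref{A}, as $q$ and $q'$ vary.

For Theorem \ref{B}, take $e$ to be a unit, and let $x_1,\dots,x_{t-1}\in A^1$. The contraction $\varphi$ of $\Phi_R$ with these elements lies in $Z^\perp$, and so do the $d_i$. In the top exterior power of $Z^\perp[1/p]$ we have
\[\varphi\wedge d_1\wedge\dots\wedge d_{t-1}=\pm\det(d_i(x_j))\,\Phi_R .\]
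By \eqref{fitt}, it follows that $\det(d_i(x_j))\,\theta\in\Fitt_R(\mathcal S^\vee)\subseteq\Fitt_R(\cX)$. These determinants generate $\Fitt_R(H^2(A))$.\qed

\section{Kurihara numbers and exact formulas}
Assume that $p\ge5$ and that $f$ has large image, and take $e$ to be a unit. In case (2)(b) of Theorem \ref{C}, let $\Sigma=\{p\}$. Otherwise, let $\Sigma$ consist of all primes dividing $Nmp$. In both cases $\cX=\mathcal S^\vee$, and the local conditions on $\bT$ at $S\setminus\Sigma$ are the unramified ones.

\subsection{Leading terms}
Call $Q$ a \textbf{Kolyvagin set} if every $\ell\in Q$ is $1$ modulo $m$ and $P_\ell$ has image zero in $R$. Let $\delta_Q$ be the coefficient of $\prod_{\ell\in Q}X_\ell$ in $\theta_Q$. Up to sign, the generators of $\cI$ are exactly the $\delta_Q$ for Kolyvagin sets $Q$.

Let $\mathfrak a=(X_\ell:\ell\in Q)$. For a Kolyvagin set, the exterior product of the two rows of \eqref{model} indexed by $\ell$ vanishes modulo $\mathfrak a$. So $\Delta_Q$ takes values in $\mathfrak a^{|Q|}$, and its coefficient of $\prod X_\ell$ is evaluation at an element $\kappa_Q\in\bigwedge^t(A^1\otimes R)$. If $Q$ lies in the base, Theorem \ref{key} gives
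\begin{equation}\label{lead}
\delta_Q\doteq\Phi_R(\kappa_Q).
\end{equation}

\begin{prop}\label{span}
The $\kappa_Q$ generate $\bigwedge^t(A^1\otimes R)$.
\end{prop}
\begin{proof}
Since $A$ is minimal, $\overline A=A^1\otimes\F$ is $\bigoplus_{v\in\Sigma}H^1(\Q_v,\bT)$. We show that the reductions $\overline\kappa_Q$ span $\bigwedge^t\overline A$.

The group $\mathrm{SL}_2(\Z_p)$ is perfect, so it lies in the image of $G_{\Q^{\mathrm{ab}}}$. Choose $\tau_0\in G_{\Q^{\mathrm{ab}}}$ acting as $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ in a basis of $T$. Put $\cH_0=\prod_jG_{\Q(T,\mu_{mp^\infty})}$. By Sah's lemma applied to $-1$, restriction to $\cH_0$ is injective on $H^1$ of $\bT$ and of $\bT^\dagger$. We use only primes with Frobenius in $\tau_0\cH_0$. Let $\mathcal V$ be the span of the resulting $\overline\kappa_Q$.

For such a prime, the exterior product of its two rows is $-X_\ell\,s_{\ell,2}\wedge u_{\ell,2}$ modulo $\mathfrak a^2$. Here the subscript denotes the second coordinate. Over $\F$, the equation $s_{\ell,2}=0$ is the cocycle condition, and $u_{\ell,2}=0$ is the transverse condition of \cite{MR}.

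Let $H_Q$ and $H_Q^\dagger$ be the Selmer groups of $\bT$ and $\bT^\dagger$ that are relaxed at $\Sigma$, transverse at $Q$ and unramified elsewhere. By global duality, their localizations at $\Sigma$ are orthogonal complements, and
\[\dim H_Q=t+\dim\ker(\loc\mid H_Q^\dagger).\]
Thus $\overline\kappa_Q\ne0$ exactly when $\loc$ is injective on both groups. In that case $\overline\kappa_Q$ spans $\bigwedge^t\loc(H_Q)$.

Such a set $Q$ exists. Impose at $\Sigma$ any subspace of $\overline A$ of codimension $t$. The resulting Selmer group and its dual have equal dimension. If they are non-zero, choose a non-zero class in each. Since $p>2$, some Frobenius in $\tau_0\cH_0$ makes both classes locally non-zero. Adding this prime lowers the dimension \cite[Lem.~4.1.7]{MR}. Eventually both groups vanish, and then $\overline\kappa_Q\ne0$.

Fix $Q$ with $\overline\kappa_Q\ne0$, and let $\ell$ have Frobenius $\tau_0g$ with $g\in\cH_0$. Evaluation at $\Fr_\ell$ modulo the image of $\tau_0-1$ gives linear forms $x_g$ on $H_Q$ and $y_g$ on $H_Q^\dagger$. Relaxing $H_Q$ at $\ell$ adds one class $c_0$. By reciprocity, we can normalize it so that $\loc(c_0)$ pairs with $H_Q^\dagger$ as $y_g$. If $c_1,\dots,c_t$ is a basis of $H_Q$, then up to a non-zero scalar
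\[\overline\kappa_{Q\ell}=u_{\ell,2}(c_0)\,\overline\kappa_Q-\sum_ix_g(c_i)\loc(c_1\wedge\dots\wedge c_{i-1}\wedge c_0\wedge c_{i+1}\wedge\dots\wedge c_t).\]

Let $E\in\mathrm{End}(\overline A)$ act on $\bigwedge^t\overline A$ as a derivation. Modulo $\overline\kappa_Q$, the vector $E\overline\kappa_Q$ depends only on the bilinear form $\langle E\loc(c),\loc(c^\dagger)\rangle$ on $H_Q\times H_Q^\dagger$. The formula shows that $E\overline\kappa_Q\in\mathcal V$ whenever this form is in the span of the $x_g\otimes y_g$.

The map $g\mapsto(x_g-x_1,y_g-y_1)$ is a homomorphism. Let $\mathcal M$ be the $\F$-span of its image. Taking second differences, we see that the span of the $x_g\otimes y_g$ contains
\begin{equation}\label{forms}
x\otimes y'+x'\otimes y\qquad\text{for all }(x,y),(x',y')\in\mathcal M .
\end{equation}

Suppose first that $\bT\not\simeq\bT^\dagger$. For $(c,c^\dagger)\ne0$, the span of $(c,c^\dagger)(\cH_0)$ is a non-zero submodule of $\bT\oplus\bT^\dagger$, so it contains one of the summands. Hence $\mathcal M$ does not annihilate $(c,c^\dagger)$. So $\mathcal M$ is the whole dual space, and the forms \eqref{forms} span all bilinear forms. Thus $\mathcal V$ is stable under $\mathfrak{gl}(\overline A)$.

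Suppose next that $\bT\simeq\bT^\dagger$. The pairing on $\bT$ is alternating, so the Tate pairing on $\overline A$ is symmetric. We have $H_Q=H_Q^\dagger$ by \cite[Prop.~1.3.2]{MR}. After rescaling, $x_g=y_g$, and the argument just given shows that $\mathcal M$ is the whole diagonal. The forms \eqref{forms} then span all symmetric forms. So $\mathcal V$ is stable under all self-adjoint $E$. These generate $\mathfrak{gl}(\overline A)$ as a Lie algebra, as one checks in an orthogonal basis.

In both cases $\mathcal V$ is a non-zero submodule of the irreducible $\mathfrak{gl}(\overline A)$-module $\bigwedge^t\overline A$. Nakayama's lemma finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{C}}
Choose finitely many Kolyvagin sets whose $\delta_Q$ generate $\cI$, and finitely many whose $\overline\kappa_Q$ span $\bigwedge^t\overline A$. Apply Theorem \ref{key} to a base containing all of them. By \eqref{lead} and Proposition \ref{span},
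\[\cI=\Phi_R\bigl(\textstyle\bigwedge^t(A^1\otimes R)\bigr),\qquad\theta\doteq\Delta_\emptyset(\Phi_R).\]

(1) If $\theta$ is a non-zero-divisor, the map in \eqref{coker} becomes an isomorphism after inverting $p$. So the matrices $\beta$ in \eqref{chdef} correspond to arbitrary homomorphisms $M'^*\oplus Z^\perp\to R^s$. The values of these on $\omega\wedge\Phi_R$ generate $\cI$, because $A^1\otimes R$ surjects onto $(Z^\perp)^*$. Hence the $\det\beta$ generate $\theta^{-1}\cI$, and $\ch_R(\cX)=\theta\cI^{-1}$.

(2) If $\cI$ has finite index, then $\Phi_R$ is a basis of $\bigwedge^tZ^\perp[1/p]$. Its multiples that lie in $\bigwedge^t(A^1\otimes R)^*$ form $\cI^{-1}\Phi_R$. By \eqref{fitt}, it suffices to show that they all come from $\bigwedge^tZ^\perp$.

In case (b) we have $t=1$, and this holds because $Z^\perp$ is saturated. In case (a), write $\cI=xR$. Since $R$ is local, $x^{-1}\Phi_R$ takes the value $1$ on some $x_1\wedge\dots\wedge x_t$. Its contractions with the $t$ products that omit one $x_i$ lie in $Z^\perp$, and their exterior product is $\pm x^{-1}\Phi_R$.\qed

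\end{document}
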